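\documentclass[english]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CP}{\mathbf{P}^1}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Vt}{\widehat{V}}
\newcommand{\Harm}{\mathcal{H}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Dir}{\mathcal{D}}
\newcommand{\dbar}{\bar{\partial}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title[Nahm transformation without boundary conditions]{Nahm transformation without boundary conditions --- finite rank implies algebraicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a harmonic bundle on an arbitrary Riemann surface has finitely many independent $L^2$ harmonic $1$-forms if and only if, up to a removable set of capacity zero, it is a wild harmonic bundle on an algebraic curve. This determines all solutions of Hitchin's equations whose Nahm transform has finite rank, and all those whose $L^2$ deformation space is finite dimensional. For every anti-self-dual connection on $\R^4$ invariant under a closed group of translations, we prove that the total rank of the Nahm transform equals the action. No asymptotic behaviour is assumed in either result.
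\end{abstract}

\maketitle

\section{Introduction}

Nahm transformation for solutions of Hitchin's equations \cite{Hit} has been studied one boundary condition at a time. One fixes finitely many points on a compact curve, prescribes the poles of the Higgs field there, and proves that a twisted Dirac operator has finite dimensional kernel. The moduli spaces of O.~Biquard and P.~Boalch \cite{BB}, which extend the tame theory of C.~Simpson \cite{Sim}, start from the same kind of choice.

Let now $X$ be any connected Riemann surface, possibly of infinite genus or with infinitely many ends, and let $E$ be any harmonic bundle on $X$. The space $\Harm(E)$ of $L^2$ harmonic $1$-forms with values in $E$ is defined without further choices. For $X\subset\C$, the fibres $\Vt_\zeta$ of the Nahm transform are the spaces $\Harm$ of the twists of $E$ by constant $1$-forms. For any $X$, the space of $L^2$ infinitesimal deformations of $E$ is $\Harm(\End E)$. We determine exactly when these spaces are finite dimensional, and find that the usual boundary conditions are forced. If $\dim\Harm(E)<\infty$, then $X$ is a compact curve minus a polar set, $E$ extends over all but finitely many points of that set, and its Higgs field has meromorphic characteristic polynomial. In particular, up to twists of rank one, wild harmonic bundles are the only solutions with finitely many $L^2$ moduli.

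Earlier work goes from boundary conditions to finiteness. Sz.~Szab\'o constructed the transform for logarithmic poles and one pole of Poincar\'e rank $1$, first with semisimple residues \cite{Sz1} and then with generic regular graded residues \cite{Sz2}. Finiteness of $L^2$-cohomology on curves is due to S.~Zucker \cite{Zuc} for variations of Hodge structure. After work of C.~Sabbah \cite{Sab} it was proved for all wild harmonic bundles by T.~Mochizuki \cite{Moc1}. There are many other harmonic bundles on open surfaces, see for instance \cite{Li,LM}, and to our knowledge no converse was known.

Section \ref{sec:harm} fixes the definitions. In Section \ref{sec:interp} we estimate $\dim\Harm(E)$ using both the de Rham and the Dolbeault complex. The former shows that this dimension hardly changes under certain twists, while the latter shows that it bounds the number of spectral points. Section \ref{sec:ext} contains a removable singularity theorem for polar sets. These results are combined in Section \ref{sec:main} to prove the characterization of wild harmonic bundles, Theorem \ref{thm:main}. Its consequences for Nahm transformation and for moduli are Corollaries \ref{cor:nahm} and \ref{cor:moduli}. In Section \ref{sec:example} we show that finite total curvature, by contrast, does not imply wildness. Finally, Section \ref{sec:asd} treats instantons, periodic instantons and monopoles by a different method. Theorem \ref{thm:asd} states that the total rank of the Nahm transform equals the action, whether finite or not. In particular, an anti-self-dual connection on $\R^4$ with finitely many $L^2$ zero modes is an ADHM instanton. In that section we treat only connections that are smooth on all of $\R^4$.

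The closest results that we know of derive algebraicity from a curvature bound. These are the theorems of A.~Huber \cite{Hub} for complete surfaces, of K.~Uhlenbeck \cite{Uhl} for instantons, and of Biquard--Jardim \cite{BJ} and Mochizuki \cite{Moc2} for doubly periodic instantons. Theorem \ref{thm:asd} is a non-abelian, four-dimensional counterpart of the Aharonov--Casher theorem and of its extension to infinite flux by G.~Rozenblum and N.~Shirokov \cite{RS}.

\section{Harmonic bundles and the fibres of Nahm transformation}\label{sec:harm}

In this section we set up notation and state the results that we take from the literature.

Let $(E,\dbar)$ be a holomorphic bundle of rank $r\geq1$ on a Riemann surface $X$. Let $\theta$ be a holomorphic $1$-form with values in $\End E$, and $h$ a Hermitian metric with Chern connection $\partial_h+\dbar$. Set
$$
D'=\partial_h+\theta^*,\qquad D''=\dbar+\theta,\qquad D=D'+D''.
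$$
These data form a \emph{harmonic bundle} if $D$ is flat. Equivalently, the Gram matrix of $h$ in a flat frame is a harmonic map to the symmetric space of positive Hermitian matrices. If $\Xb$ is compact and $S\subset\Xb$ is finite, a harmonic bundle on $\Xb\setminus S$ is \emph{wild} if the coefficients of the characteristic polynomial of $\theta$ are meromorphic on $\Xb$. This includes the tame case and all ramified irregular singularities.

The $L^2$-norm of a $1$-form is conformally invariant. We may therefore define
$$
\Harm(E)=\{\alpha\in L^2(X,E\otimes\Omega^1):\ D'\alpha=D''\alpha=0\},\qquad b(E)=\dim\Harm(E)\in\mathbf N\cup\{\infty\}.
$$
For $\delta=D$ or $\delta=D''$, let $\Zc(\delta)$ be the space of $L^2$ $1$-forms that are $\delta$-closed as distributions. Let $\Bc(\delta)$ be the $L^2$-closure of $\delta C_c^\infty(X,E)$. On $1$-forms the K\"ahler identities read $(D')^*=i*D''$ and $(D'')^*=-i*D'$. Hence $\Harm(E)=\ker\delta\cap\ker\delta^*$ for both choices of $\delta$, so
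\begin{equation}\label{eq:hodge}
\Harm(E)\cong\Zc(D)/\Bc(D)\cong\Zc(D'')/\Bc(D'').
\end{equation}
The middle term depends only on the flat bundle and on $h$ up to bounded equivalence. By elliptic regularity every class has a smooth representative.

For a holomorphic $1$-form $\omega$ on $X$, let $E_\omega$ be the harmonic bundle $(E,\dbar,\theta-\omega,h)$. Its flat connection is $D-\omega-\bar\omega$. If $X\subset\C$ has coordinate $z$, the fibre of the Nahm transform at $\zeta\in\C$ is
$$
\Vt_\zeta=\Harm(E_{\zeta dz/2}).
$$
The flat connection of $E_{\zeta dz/2}$ is unitarily equivalent to the twist $D-\zeta\,dz$ used in \cite{Sz1,Sz2}.

\begin{thm}[{\cite[Chapters 5 and 8]{Moc1}}]\label{thm:moc}
A wild harmonic bundle $E$ satisfies $b(E)<\infty$.
\end{thm}

Indeed, the $L^2$-cohomology of $D''$ for a Poincar\'e-like metric is the hypercohomology of a complex of coherent sheaves on $\Xb$. As this metric is complete, \eqref{eq:hodge} is a quotient of the first cohomology space.

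A closed subset $K$ of a Riemann surface is \emph{polar} if it has logarithmic capacity zero in every chart. We use the following classical properties \cite{Ran,SN}.
\begin{enumerate}
\item[(P1)] $K$ has area zero and disconnects no connected open set. If it is compact, it is covered by the interiors of finitely many disjoint smooth closed discs of arbitrarily small diameter.
\item[(P2)] Bounded holomorphic functions, and subharmonic functions that are bounded above, extend across $K$.
\item[(P3)] If $K$ is compact, there are smooth functions $0\leq\chi_n\leq1$ vanishing near $K$ such that $\chi_n\to1$ almost everywhere and $\|d\chi_n\|_{L^2}\to0$.
\end{enumerate}

\section{de Rham and Dolbeault interpretations}\label{sec:interp}

Our lower bounds for $b(E)$ come from one observation. Let $\delta$ be $D$ or $D''$, and let $\beta$ be a compactly supported smooth $1$-form with values in $E^\vee$ that is closed for the dual operator. By Stokes' theorem, $\alpha\mapsto\int\alpha\wedge\beta$ vanishes on $\Bc(\delta)$. So for compactly supported closed forms $\alpha_i$ and $\beta_j$ with values in $E$ and $E^\vee$ we have
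\begin{equation}\label{eq:pairing}
b(E)\geq\rk\Big(\int_X\alpha_i\wedge\beta_j\Big)_{i,j}.
\end{equation}

\subsection{The de Rham complex}

\begin{lem}\label{lem:top}
Let $\Omega\subset X$ be a compact connected subsurface of genus $g$ with $n\geq1$ smooth boundary circles. Let $T_1,\dots,T_n$ be the monodromies of $D$ along these circles. Then
$$
b(E)\geq r(2g-2)+\sum_{j=1}^n\rk(T_j-1).
$$
\end{lem}

\begin{proof}
Let $V$ be the local system of flat sections. By \eqref{eq:pairing} and Poincar\'e duality, $b(E)$ is at least the rank of $H^1(\Omega,\partial\Omega;V)\to H^1(\Omega;V)$. The Euler characteristic shows that the source has dimension at least $r(2g-2+n)$. The kernel is a quotient of $H^0(\partial\Omega;V)$, which has dimension $\sum_j(r-\rk(T_j-1))$.
\end{proof}

The next lemma is a quantitative form of the known principle that finiteness of reduced $L^2$-cohomology depends only on the geometry at infinity; compare \cite{Lott}.

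\begin{lem}\label{lem:excision}
For $i=1,2$ let $E_i$ be a harmonic bundle on a possibly disconnected surface $X_i$, with local system $V_i$. Let $\Omega_i\subset X_i$ be a compact subsurface with smooth boundary. Suppose that a biholomorphism between neighbourhoods of the two sets $\overline{X_i\setminus\Omega_i}$ identifies these sets, and that it lifts to an isomorphism of flat bundles which is bounded with bounded inverse. Then
$$
b(E_1)\leq b(E_2)+\dim H^1(\Omega_1;V_1)+\dim H^0(\Omega_2;V_2).
$$
\end{lem}

\begin{proof}
We drop the index. Let $\Zc_0\subset\Zc(D)$ consist of the forms vanishing on $\Omega$, and let $\Bc_0$ be the closure of $DC_c^\infty(X\setminus\Omega,E)$. By hypothesis, $\Zc_0/\Bc_0$ is the same for $i=1$ and $i=2$. It suffices to show that
$$
\Zc_0/\Bc_0\longrightarrow\Zc(D)/\Bc(D)
$$
has cokernel of dimension at most $\dim H^1(\Omega;V)$ and kernel of dimension at most $\dim H^0(\Omega;V)$.

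If a smooth $\alpha\in\Zc(D)$ has trivial class in $H^1(\Omega;V)$, then $\alpha=Dv$ near $\Omega$. For a suitable cut-off function $\chi$ we get $\alpha-D(\chi v)\in\Zc_0$. This bounds the cokernel.

Now let $\alpha\in\Zc_0$ be the limit of $Du_k$, where $u_k\in C_c^\infty(X,E)$. Then $Du_k\to0$ in $L^2(\Omega)$. By the Poincar\'e inequality there are flat sections $c_k$ on $\Omega$ with $u_k-c_k\to0$ in $W^{1,2}(\Omega)$. Let $T$ be a bounded linear operator extending $W^{1,2}$ sections on $\Omega$ to $W^{1,2}$ sections supported in a fixed compact subset of $X$. The section $v_k=u_k-T(u_k|_\Omega)$ has compact support and vanishes on $\Omega$, so $Dv_k\in\Bc_0$. Moreover $Dv_k+DTc_k\to\alpha$. The space $\Bc_0+DT(H^0(\Omega;V))$ is closed, since its second summand is finite dimensional. Hence it contains $\alpha$, which bounds the kernel.
\end{proof}

\begin{lem}\label{lem:twist}
If $u$ is a bounded complex-valued harmonic function on $X$, then $b(E_{\partial u})=b(E)$.
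\end{lem}

\begin{proof}
If $u$ is real, the flat connection of $E_{\partial u}$ is $D-du=e^u\circ D\circ e^{-u}$, and \eqref{eq:hodge} gives the claim.

Next, $b$ does not change when $\theta$ is replaced by $c\theta$ with $|c|=1$. Indeed, if $\alpha',\alpha''$ are the components of $\alpha$ of types $(1,0)$ and $(0,1)$, the equations of $\Harm(E)$ are
$$
\dbar\alpha'+\theta\wedge\alpha''=0,\qquad\partial_h\alpha''+\theta^*\wedge\alpha'=0,
$$
and they are preserved by $(\theta,\alpha')\mapsto(c\theta,c\alpha')$. Thus for real $u$ the Higgs fields $\theta-i\partial u$, $-i\theta-\partial u$, $-i\theta$ and $\theta$ all give the same value of $b$. The general case follows by twisting with the real and imaginary parts in turn.
\end{proof}

\subsection{The Dolbeault complex}

We use Dolbeault representatives supported near the spectral points, as in \cite{BJ} and \cite[Section 9]{Sz2}. Pairing them with dual representatives shows that they are independent, whatever happens at infinity.

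\begin{lem}\label{lem:zeros}
The number of distinct isolated zeros of $\det\theta$ is at most $b(E)$.
\end{lem}

\begin{proof}
Write $\theta=f\,dz$ on a small disc in which $z=0$ is the only zero of $\det f$. Since $f^{-1}$ has a pole at $0$, there are holomorphic sections $s$ of $E$ and $s'$ of $E^\vee$ such that $\langle f^{-1}s,s'\rangle dz$ has non-zero residue. Choose cut-off functions $\chi,\psi$ supported in the disc and equal to $1$ near $0$, with $\chi=1$ near the support of $\psi$. Set
$$
\alpha=\chi s\,dz+f^{-1}s\,\dbar\chi,\qquad\beta=-\psi s'\,dz+(f^t)^{-1}s'\,\dbar\psi.
$$
These forms are smooth. Away from $0$ they equal $(\dbar+\theta)(\chi f^{-1}s)$ and $(\dbar-\theta^t)(\psi(f^t)^{-1}s')$, so they are closed. Furthermore
$$
\int\alpha\wedge\beta=\int\langle f^{-1}s,s'\rangle\,dz\wedge\dbar\psi\neq0
$$
by the residue theorem. Using disjoint discs for distinct zeros, we obtain an invertible diagonal matrix in \eqref{eq:pairing}.
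\end{proof}

\section{Extension of a harmonic bundle over a polar set}\label{sec:ext}

When $K$ is a point, the following result is contained in the local theory of \cite{Sim}. Note that it assumes no bound on $h$ or on the norm of $\theta$.

\begin{thm}\label{thm:removable}
Let $K$ be a closed polar subset of a Riemann surface $W$, and let $E$ be a harmonic bundle on $W\setminus K$. Suppose that each point of $K$ has a coordinate neighbourhood $U$ such that, on $U\setminus K$, the flat bundle is trivial and the eigenvalues of $\theta/dz$ are bounded. Then $E$ extends to a harmonic bundle on $W$.
\end{thm}

\begin{proof}
The local system extends uniquely to $W$, and we must extend the metric. We work in a disc $U$ centred at a point $z=0$ of $K$, and write $\theta=f\,dz$. Let $H$ be the Gram matrix of a flat frame $e_1,\dots,e_r$ on $U\setminus K$, and set
$$
\varphi=\sum_{k=1}^r\log\tr\textstyle\bigwedge^kH.
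$$
This function plays the role of the pseudoconvex exhaustion of a period domain found by Griffiths and Schmid \cite{GS}. We will prove below:

\begin{lem}\label{lem:convex}
There are constants $c,M>0$ such that $\varphi_{z\bar z}\geq2c|\varphi_z|^2-M$ on $U\setminus K$.
\end{lem}

Put $\psi=\varphi+(M+1)|z|^2$, and shrink $U$ so that $2c(M+1)^2|z|^2\leq1$. Then
$$
\psi_{z\bar z}\geq2c|\varphi_z|^2+1\geq c|\psi_z|^2,
$$
which says that $e^{-c\psi}$ is superharmonic. By (P2) it extends to a non-negative superharmonic function on $U$. The extension is strictly positive by the minimum principle, and it is lower semicontinuous. Hence $\varphi$ is bounded above near $0$.

The same argument applied to $(\det E)^\vee$ bounds $\det H$ below by a positive constant. Since $\tr\bigwedge^kH\geq(\det H)^{k/r}$, each summand of $\varphi$ is bounded below, and therefore also above. In particular $\tr H$ is bounded. So near $0$ the harmonic map $H$ takes its values in a compact set of positive matrices.

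Choose a small smooth disc $B$ around $0$ whose boundary avoids $K$. The target is complete, simply connected and non-positively curved. So there is a smooth harmonic map $H'$ on $B$ with the same boundary values as $H$ \cite{Ham}, and the distance between $H$ and $H'$ is subharmonic on $B\setminus K$. This distance is bounded and vanishes on $\partial B$. By (P2) and the maximum principle it vanishes identically, so $H'$ is the required extension.

\begin{proof}[Proof of Lemma \ref{lem:convex}]
A non-zero flat section $v$ of a harmonic bundle satisfies $\partial_hv=-\theta v$ and $\dbar v=-\theta^*v$. As $f$ is holomorphic, we get
$$
(|v|^2)_z=-2h(fv,v),\qquad(|v|^2)_{z\bar z}=2|fv|^2+2|f^*v|^2.
$$
With $a=h(fv,v)/|v|^2$ this gives
\begin{equation}\label{eq:logv}
(\log|v|^2)_z=-2a,\qquad(\log|v|^2)_{z\bar z}=2\,\frac{|(f-a)v|^2+|(f^*-\bar a)v|^2}{|v|^2}.
\end{equation}
We apply this to the section $v_k=(e_{i_1}\wedge\dots\wedge e_{i_k})_{i_1<\dots<i_k}$ of a direct sum of copies of $\bigwedge^kE$, for which $|v_k|^2=\tr\bigwedge^kH$. The first formula gives $|\varphi_z|\leq C|f|$, where $C$ denotes constants depending only on $r$.

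Fix a point. A constant unitary change of the flat frame does not alter the functions $|v_k|$. We may thus assume that at this point the $e_i$ are orthogonal and $|e_1|\geq\dots\geq|e_r|$. Let $(f_{ij})$ be the matrix of $f$ in the basis $e_i/|e_i|$. The component $w=e_1\wedge\dots\wedge e_k$ of $v_k$ has $|w|^2\geq2^{-r}|v_k|^2$. In \eqref{eq:logv} we keep only the parts of $fw$ and $f^*w$ orthogonal to $w$, and find
$$
(\log|v_k|^2)_{z\bar z}\geq2^{1-r}\sum_{i\leq k<j}\big(|f_{ij}|^2+|f_{ji}|^2\big).
$$
Summing over $k$ gives $\varphi_{z\bar z}\geq2^{1-r}\sum_{i\neq j}|f_{ij}|^2$.

By Gershgorin's theorem, each connected component of the union of the discs with centre $f_{ii}$ and radius $\sum_{j\neq i}|f_{ij}|$ contains an eigenvalue of $f$. If $\rho$ bounds the eigenvalues, it follows that $|f|^2\leq C(\rho^2+\sum_{i\neq j}|f_{ij}|^2)$. Altogether $|\varphi_z|^2\leq C(\rho^2+\varphi_{z\bar z})$.
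\end{proof}

This finishes the proof of Theorem \ref{thm:removable}.
\end{proof}

\section{Characterization of wild harmonic bundles}\label{sec:main}

\begin{thm}\label{thm:main}
Let $E$ be a harmonic bundle of rank $r\geq1$ on a connected Riemann surface $X$. The following conditions are equivalent.
\begin{enumerate}
\item The space $\Harm(E)$ is finite dimensional.
\item There are a compact Riemann surface $\Xb$, a compact polar set $K\subset\Xb$ and a finite set $S\subset K$ such that $X=\Xb\setminus K$ and $E$ is the restriction of a wild harmonic bundle on $\Xb\setminus S$.
\end{enumerate}
If $X$ is given as a domain in a compact Riemann surface, that surface may be taken for $\Xb$.
\end{thm}

\begin{proof}
Assume (2), and let $\alpha\in\Harm(E)$. Test the equations $D'\alpha=D''\alpha=0$ against $\chi_nv$, where $\chi_n$ is as in (P3) and $v$ has compact support in $\Xb\setminus S$. In the limit we see that the equations hold on $\Xb\setminus S$. So (1) follows from Theorem \ref{thm:moc}.

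From now on assume that $b(E)<\infty$. We may assume that $X$ is not compact.

\medskip
\emph{Step 1: $X$ is a domain in a compact surface.}
Lemma \ref{lem:top} bounds the genus of the compact subsurfaces of $X$, so $X$ has finite genus. By Bochner's theorem \cite{Boc}, such a surface is biholomorphic to a domain in a compact Riemann surface. Fix any such embedding $X\subset\Xb$ and let $K=\Xb\setminus X$.

\medskip
\emph{Step 2: $K$ is polar.}
Suppose that it is not. Countable unions of polar sets are polar, so there are infinitely many points all of whose neighbourhoods meet $K$ in a non-polar set. Given $N$, choose disjoint closed coordinate discs $B_0,\dots,B_N$ around such points, small enough not to cover $X$. By Frostman's theorem there is a probability measure $\mu_j$ with bounded logarithmic potential whose support lies in $K$ and in the interior of $B_j$. For $1\leq j\leq N$ let $u_j$ be a real function on $\Xb$ with Laplacian $\mu_j-\mu_0$. It is bounded, and harmonic away from the two supports.

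The forms $\partial u_j$ are holomorphic on the connected set $\Xb\setminus\bigcup B_i$. For $i\geq1$, the period of $\partial u_j$ around $B_i$ is non-zero exactly when $i=j$. So these forms are linearly independent on that set. Since it meets $X$, they are linearly independent on $X$ as well. Let $L$ be their complex span.

There are points $x_1,\dots,x_N\in X$ such that evaluation $L\to\bigoplus_jT^*_{x_j}X$ is an isomorphism. Choose $\omega\in L$ so that $\omega(x_j)$ is an eigenvalue of $\theta(x_j)$ for $j<N$, but not for $j=N$. Then $\det(\theta-\omega)$ is not identically zero, and it has at least $N-1$ zeros. Lemmas \ref{lem:twist} and \ref{lem:zeros} give
$$
b(E)=b(E_\omega)\geq N-1.
$$
As $N$ is arbitrary, this is a contradiction.

\medskip
\emph{Step 3: the characteristic polynomial of $\theta$ is meromorphic on $\Xb$.}
Cover $K$ by finitely many discs as in (P1), and let $\Omega\subset X$ be the complement of their interiors.

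If $\Xb$ has genus zero, take a double cover $\pi$ branched at four interior points of $\Omega$. It is trivial near the discs. Lemma \ref{lem:excision}, applied to $\pi^{-1}(X)$ and to two disjoint copies of $X$, gives $b(\pi^*E)<\infty$. The assertion for $\pi^*E$ implies the one for $E$. So in this step we may assume that $\Xb$ carries a non-zero holomorphic $1$-form $\omega$.

For $\zeta\in\C$, the form $\zeta\omega+\overline{\zeta\omega}$ has a bounded primitive $u$ near the discs. There $e^u$ is a bounded isomorphism, with bounded inverse, between the flat bundles of $E$ and $E_{\zeta\omega}$. The cohomology of a local system of rank $r$ on $\Omega$ has dimension bounded in terms of $r$ and $\Omega$. By Lemma \ref{lem:excision}, $b(E_{\zeta\omega})$ is therefore bounded independently of $\zeta$.

Discard the at most $r$ values of $\zeta$ for which $\det(\theta-\zeta\omega)$ vanishes identically. For the remaining values, the number of distinct zeros of this determinant in $X$ is bounded by Lemma \ref{lem:zeros}. Let this number attain its maximum $n$ at $\zeta_0$. Surround the $n$ zeros of $\det(\theta-\zeta_0\omega)$ by disjoint closed discs in $X$, and let $X_0$ be the complement of these discs in $X$. By Hurwitz's theorem there is $\varepsilon>0$ such that, for $|\zeta-\zeta_0|<\varepsilon$, the value $\zeta$ is not discarded and $\det(\theta-\zeta\omega)$ has a zero in each disc. By maximality it has none in $X_0$.

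On $X_0$ consider the holomorphic endomorphism $G=(\theta-\zeta_0\omega)^{-1}\omega$. Since
$$
\theta-\zeta\omega=(\theta-\zeta_0\omega)\big(1-(\zeta-\zeta_0)G\big),
$$
the eigenvalues of $G$ have absolute value at most $1/\varepsilon$. As $X_0\cup K$ is a neighbourhood of $K$, the characteristic polynomial of $G$ extends holomorphically across $K$ by (P2). Moreover $\det G$ vanishes in $X_0$ only at the finitely many zeros of $\omega$. The claim now follows from $\theta=(\zeta_0+G^{-1})\omega$.

\medskip
\emph{Step 4: the monodromy is locally trivial outside a finite set.}
Let $S_1$ be the set of points $p\in K$ such that the flat bundle is non-trivial on $U\setminus K$ for every connected open neighbourhood $U$ of $p$. Let $p_1,\dots,p_N\in S_1$ be distinct. Cover $K$ by discs $B_j$ as in (P1), with $p_j\in B_j$ for $j\leq N$. For each $j\leq N$, some loop $\gamma_j$ in the interior of $B_j$ avoids $K$ and has non-trivial monodromy.

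Cover $K$ again by smaller disjoint discs, contained in the interiors of the $B_j$ and avoiding these loops. The fundamental group of the complement of the smaller discs in $B_j$ is generated by conjugates of their boundary circles. So for each $j\leq N$ one of these circles has non-trivial monodromy. Applying Lemma \ref{lem:top} to the complement in $\Xb$ of the interiors of all the smaller discs, we get $b(E)\geq N-2r$. Hence $S_1$ is finite.

\medskip
\emph{Step 5: conclusion.}
Let $S$ be the union of $S_1$ and the finite set of poles of the characteristic polynomial. The hypotheses of Theorem \ref{thm:removable} hold at every point of $K\setminus S$. Thus $E$ extends to $\Xb\setminus S$, and the extension is wild by Step 3.
\end{proof}

\begin{cor}\label{cor:nahm}
Let $E$ be a harmonic bundle on a domain $X\subset\C$. Then exactly one of the following holds.
\begin{enumerate}
\item $\CP\setminus X$ is polar, $E$ extends to a wild harmonic bundle on the complement of a finite subset of $\CP$, and $\Vt_\zeta$ is finite dimensional for every $\zeta\in\C$.
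\item $\Vt_\zeta$ is infinite dimensional for every $\zeta\in\C$.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:main} to $E_{\zeta dz/2}$ with $\Xb=\CP$. Condition (2) of that theorem does not depend on $\zeta$, because $dz$ is meromorphic and we may add $\infty$ to $S$.
\end{proof}

A variation of $D$ is a $1$-form $\alpha$ with values in $\End E$. The linearized Hitchin equations, together with orthogonality to the unitary gauge orbit, read $D\alpha=D^*\alpha=0$. Thus $\Harm(\End E)$ is the space of infinitesimal deformations of finite length for the $L^2$ metric.

\begin{cor}\label{cor:moduli}
Let $E$ be a harmonic bundle on a connected Riemann surface $X$. Then $\Harm(\End E)$ is finite dimensional if and only if $E\cong E'\otimes L$, where $E'$ satisfies condition (2) of Theorem \ref{thm:main} and $L$ is a harmonic line bundle on $X$.
\end{cor}

\begin{proof}
The condition is sufficient, because $\End E=\End E'$ then extends to a wild harmonic bundle.

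For the converse we may assume that $X$ is not compact. By Theorem \ref{thm:main}, $\End E$ extends to a wild harmonic bundle on some $\Xb\setminus S$, and we may take $S\neq\emptyset$. The projective monodromy of $E$ then factors through the free group $\pi_1(\Xb\setminus S)$, so it lifts to a representation of that group in $\mathrm{SL}_r(\C)$. Hence, as a flat bundle, $E=E'\otimes L$, where $E'$ extends to $\Xb\setminus S$ and $L^r=\det E$.

Give $L$ the harmonic metric $(\det h)^{1/r}$. Then $E'=E\otimes L^\vee$ is harmonic, and its Higgs field is the trace-free part of $\theta$. The eigenvalues of this field are averages of eigenvalues of $\operatorname{ad}\theta$. So they are locally bounded on $\Xb\setminus S$ and grow at most polynomially at $S$. By Theorem \ref{thm:removable}, $E'$ extends to $\Xb\setminus S$, and the extension is wild.
\end{proof}

\section{An essential singularity of finite total curvature}\label{sec:example}

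In view of \cite{Hub,Uhl,Moc2}, one might expect that integrability of the curvature also implies wildness. We now show that it does not. Solutions of the scalar equation below with transcendental $q$ were studied by Q.~Li \cite{Li}; what we need is the curvature estimate.

\begin{prop}
There is an irreducible harmonic bundle of rank $2$ on $\C$ with $\tr\theta=0$ and $\det\theta=-ze^z$ whose Chern curvature tends to zero at infinity and lies in $L^p(\C)$ for all $1\leq p\leq\infty$.
\end{prop}

\begin{proof}
Let $q=ze^z$, $\theta=\left(\begin{smallmatrix}0&q\\1&0\end{smallmatrix}\right)dz$ and $h=\operatorname{diag}(e^{-v},e^v)$. This Higgs bundle is irreducible, since $q$ has no entire square root. The metric is harmonic if
$$
v_{z\bar z}=e^{2v}-|q|^2e^{-2v}.
$$
Writing $2v=\log|q|+u$, this becomes $\Delta u=16|q|\sinh u-2\pi\delta_0$. The norm of the curvature is a constant multiple of $|q\sinh u|$.

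The right-hand side of the equation for $v$ increases with $v$. So on the disc $|z|\leq n$ there is a unique smooth solution $v_n$ for which $u_n=0$ on the boundary. The maximum principle gives $u_n\geq0$, and then $v_{n+1}\geq v_n$. The outward derivative of $u_n$ is non-positive, so
$$
\int_{|z|\leq n}|q|\sinh u_n\leq\pi/8.
$$
The functions $e^{2v_n}\leq2|q|\sinh u_n+|q|$ are subharmonic and locally bounded in $L^1$, hence locally uniformly bounded. Therefore $v_n$ increases to a smooth solution on $\C$ with $u\geq0$ and $|q|\sinh u\in L^1$.

On a unit disc centred at a point $z$ with $|z|\geq2$, the function $\sinh u$ is subharmonic and $|q|$ varies by a bounded factor. So $|q|\sinh u$ at $z$ is at most a constant times its integral over this disc, which tends to zero as $z\to\infty$.
\end{proof}

By Corollaries \ref{cor:nahm} and \ref{cor:moduli}, this bundle has a Nahm transform of infinite rank and an infinite dimensional $L^2$ deformation space.

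\section{Computation of the transformed rank for anti-self-dual connections}\label{sec:asd}

In this section we turn to Nahm transformation in dimension four. Let $\Lambda\subset\R^4$ be a closed subgroup. Let $E$ be a $\Lambda$-equivariant Hermitian bundle of rank $r$ on $\R^4$ with a smooth invariant anti-self-dual unitary connection $\nabla$. The action density is
$$
e=\frac1{8\pi^2}|F_\nabla|^2=-\frac1{8\pi^2}\sum_{\mu<\nu}\tr F_{\mu\nu}^2.
$$
Let $\Dir=\sum_\mu\sigma_\mu\nabla_\mu$ be the Dirac operator from $S^+\otimes E$ to $S^-\otimes E$, where the $2\times2$ matrices $\sigma_\mu$ satisfy $\tr(\sigma_\mu\sigma_\nu^*)=2\delta_{\mu\nu}$. Anti-self-duality gives
\begin{equation}\label{eq:weitz}
\Dir^*\Dir=1_{S^+}\otimes\nabla^*\nabla.
\end{equation}

Fix a Haar measure on $\Lambda$. Give $Y=\R^4/\Lambda$ the quotient measure, and the group $\widehat\Lambda$ of unitary characters the dual measure. The fibre $\Vt_\xi$ of the Nahm transform at $\xi\in\widehat\Lambda$ consists of the solutions of $\Dir^*\psi=0$ on which $\Lambda$ acts by $\xi$ and for which $\int_Y|\psi|^2<\infty$. Taking $\Lambda=0$, $\R$, $\mathbf Z$ and $\mathbf Z^2$ gives the transforms of instantons, monopoles, calorons and doubly periodic instantons respectively.

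\begin{thm}\label{thm:asd}
For every such connection, the following equality holds in $[0,\infty]$:
$$
\int_{\widehat\Lambda}\dim\Vt_\xi\,d\xi=\frac1{8\pi^2}\int_Y|F_\nabla|^2.
$$
\end{thm}

\begin{proof}
Let $P$ be the orthogonal projection onto the kernel of $\Dir^*$ in $L^2(\R^4,S^-\otimes E)$. Let $p=\sum_n|\psi_n|^2$, where $(\psi_n)$ is an orthonormal basis of this kernel. The function $p$ is $\Lambda$-invariant. The kernel is the orthogonal complement of $\Dir C_c^\infty$. So Fourier transformation along $\Lambda$ turns $P$ into the direct integral of the projections $P_\xi$ onto the spaces $\Vt_\xi$. Identify $\R^4$ measurably and equivariantly with $Y\times\Lambda$, and let $Q$ be the product of $Y$ with a subset of $\Lambda$ of measure $1$. Plancherel's formula for Hilbert--Schmidt norms gives
$$
\int_Yp=\|P1_Q\|_{HS}^2=\int_{\widehat\Lambda}\|P_\xi\|_{HS}^2\,d\xi=\int_{\widehat\Lambda}\dim\Vt_\xi\,d\xi.
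$$
Call this quantity $N$. We compare $p$ with $e$ by means of the following lemma, whose proof is postponed.

\begin{lem}\label{lem:anomaly}
There is a locally bounded $\Lambda$-invariant function $R\geq0$ such that
$$
p-e=\Delta R
$$
as distributions, where $\Delta=\sum_\mu\partial_\mu^2$. Moreover, there are $\varepsilon,C_1>0$ depending only on $r$ such that, for all $x$ and all $s>0$,
$$
\int_{B(x,s)}e\leq\varepsilon\quad\Longrightarrow\quad R(x)\leq C_1s^{-2}.
$$
\end{lem}

The space $Y$ is the product of a compact torus with $\R^d$, the orthogonal complement of the span of $\Lambda$. Let $Y_\rho$ be the part of $Y$ over the ball of radius $\rho$ in $\R^d$, and put $m(\rho)=\int_{Y_\rho}e$. This is finite for every $\rho$. Below, $C$ denotes constants depending only on $r$, on $\Lambda$ and on its measure.

If $R(x)>C_1s^{-2}$, then $\int_{|y|<s}e(x+y)\,dy>\varepsilon$. Integrating over $x\in Y_\rho$ gives
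$$
\vol\{x\in Y_\rho:R(x)>C_1s^{-2}\}\leq Cs^4m(\rho+s).
$$
Integrating this distribution function, we obtain for every $\sigma>0$
\begin{equation}\label{eq:R}
\int_{Y_\rho}R\leq C\sigma^{-2}\rho^d+C\sigma^2m(\rho+\sigma).
\end{equation}
Let $0\leq\chi\leq1$ be a smooth function equal to $1$ on $Y_\rho$ and supported in $Y_{\rho+w}$, with $|\Delta\chi|\leq Cw^{-2}$. We have $\int_Y\chi(p-e)=\int_YR\,\Delta\chi$. Applying \eqref{eq:R} on $Y_{\rho+w}$ with $\sigma=\eta w$, where $0<\eta\leq1$, we find
\begin{equation}\label{eq:key}
\Big|\int_Y\chi\,(p-e)\Big|\leq C\eta^2m(\rho+2w)+C\eta^{-2}w^{-4}(\rho+w)^d.
\end{equation}

We first show that $N<\infty$ implies finite action. Fix $\eta$ with $C\eta^2\leq1/32$. For $\rho\geq1$ set $\rho_j=(2-2^{-j})\rho$. Apply \eqref{eq:key} with radius $\rho_j$ and $w=2^{-j-2}\rho$. Since $d\leq4$, we get
$$
m(\rho_j)\leq N+\tfrac1{32}m(\rho_{j+1})+C\,16^j.
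$$
The numbers $m(\rho_j)$ are bounded by $m(2\rho)$. Iteration therefore yields
$$
m(\rho)\leq\sum_{j\geq0}32^{-j}(N+C\,16^j)\leq2N+2C,
$$
and this bound is independent of $\rho$. So if the action is infinite, then $N$ is infinite too.

Suppose now that the action $m(\infty)$ is finite. If $d\leq3$, take $w=\rho\to\infty$ in \eqref{eq:key}. This gives $|N-m(\infty)|\leq C\eta^2m(\infty)$, and we let $\eta\to0$. If $d=4$, then $\Lambda=0$ and the connection extends to $S^4$ by Uhlenbeck's theorem \cite{Uhl}. For such a connection the $L^2$ solutions of $\Dir^*\psi=0$ on $\R^4$ correspond to the harmonic spinors on $S^4$, and their number equals $\int e$ by the index theorem \cite[Chapter 3]{DK}.

It remains to prove the lemma. Its first assertion is a form of the axial anomaly, of the kind used for connections of finite action in \cite{BCL}. We derive it from heat kernels, which require no decay.

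\begin{proof}[Proof of Lemma \ref{lem:anomaly}]
As $\R^4$ is complete, the full Dirac operator and its square are essentially self-adjoint \cite{Che}. Let $k_t(x)$ and $q_t(x)$ be the traces on the diagonal of the kernels of $e^{-t\nabla^*\nabla}$ and $e^{-t\Dir\Dir^*}$, and put $k_t^0=r(4\pi t)^{-2}$. We use three standard facts.
\begin{itemize}
\item By Kato's inequality, the kernel of $e^{-t\nabla^*\nabla}$ is dominated by the scalar heat kernel. In particular $0\leq k_t\leq k_t^0$.
\item By the spectral theorem, $q_t$ decreases to $p$ as $t\to\infty$.
\item By \eqref{eq:weitz} and the local index theorem \cite{BGV}, $q_t-2k_t\to e$ locally uniformly as $t\to0$. (The short time expansion is local, by finite propagation speed.)
\end{itemize}

Let $\kappa_t(x)$ be the operator $v\mapsto(e^{-t\nabla^*\nabla/2}v)(x)$ from $L^2(\R^4,E)$ to $E_x$. In Hilbert--Schmidt norm, $k_t=|\kappa_t|^2$. The heat equation reads $\sum_\mu\nabla_\mu^2\kappa_t=2\partial_t\kappa_t$, so
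$$
\Delta k_t=2|\nabla\kappa_t|^2+2\partial_tk_t.
$$
On the other hand $-\partial_te^{-t\Dir\Dir^*}=\Dir e^{-t\Dir^*\Dir}\Dir^*$. By \eqref{eq:weitz} and $\tr(\sigma_\mu\sigma_\nu^*)=2\delta_{\mu\nu}$, taking the trace on the diagonal gives $-\partial_tq_t=2|\nabla\kappa_t|^2$. Hence
\begin{equation}\label{eq:transgression}
\partial_t(q_t-2k_t)=\Delta(k_t^0-k_t).
\end{equation}
Define
$$
R=\int_0^\infty(k_t^0-k_t)\,dt\geq0.
$$

To bound $R$ we may take $s=1$, by scaling. Suppose that the action in $B(x,1)$ is at most a small $\varepsilon$. Uhlenbeck's gauge theorem and elliptic regularity give a gauge on $B(x,1/2)$ in which each derivative of the connection form is bounded by a constant depending only on its order and on $r$ \cite[Section 2.3]{DK}. The heat parametrix of $\nabla^*\nabla$, cut off inside this ball, then has uniformly bounded coefficients. By Duhamel's formula and the domination by the scalar kernel, its error is also bounded uniformly. The first correction term on the diagonal is a multiple of the scalar curvature, so it vanishes. Thus
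$$
k_t(x)=(4\pi t)^{-2}\big(r+O(t^2)\big)\qquad(0<t\leq1),
$$
with a constant depending only on $r$. For $t\geq1$ we use $k_t^0-k_t\leq k_t^0$. Together these estimates give $R(x)\leq C_1$.

In particular $R$ is locally bounded. Integrating \eqref{eq:transgression} over $0<t<\infty$ against a test function now gives $p-e=\Delta R$.
\end{proof}

This finishes the proof of Theorem \ref{thm:asd}.
\end{proof}

\begin{cor}
Let $\nabla$ be a smooth anti-self-dual unitary connection on $\R^4$.
\begin{enumerate}
\item If $\Dir^*$ has finite dimensional $L^2$ kernel, then $\nabla$ extends to an instanton on $S^4$. In particular it is given by the ADHM construction.
\item If the structure group is $\mathrm{SU}(r)$ and the space of $L^2$ infinitesimal deformations in Coulomb gauge is finite dimensional, the same conclusion holds.
\item If $\nabla$ is periodic under a discrete group $\Lambda$ and the dimensions of the $\Vt_\xi$ are bounded, then its action on $\R^4/\Lambda$ is finite.
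\end{enumerate}
\end{cor}

\begin{proof}
Part (1) follows from Theorem \ref{thm:asd} with $\Lambda=0$, together with \cite{Uhl} and \cite[Chapter 3]{DK}. In (2), the complexified deformation space is the sum of two copies of the $L^2$ kernel of $\Dir^*$ for the bundle of trace-free endomorphisms. The action of this bundle is $2r$ times that of $E$, so the latter is finite. In (3), the group $\widehat\Lambda$ is compact and so has finite measure.
\end{proof}

\end{document}
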